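\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref,yhmath}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator{\res}{res}
\newtheorem{MainThm}{Theorem}
\renewcommand{\theMainThm}{\Alph{MainThm}}
\newtheorem*{thm}{Theorem}
\newtheorem*{prop}{Proposition}
\newtheorem*{lem}{Lemma}
\newtheorem*{cor}{Corollary}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}
\newcommand{\w}[1]{\wideparen{#1}}
\newcommand{\ho}{\mathbin{\widehat{\otimes}}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\renewcommand{\O}{\mathcal{O}}
\renewcommand{\L}{\mathcal{L}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\Aa}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
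\newcommand{\ZZ}{\mathbb{Z}}

\begin{document}
\title[$\w{\D}$-modules of finite multiplicity]{$\w{\D}$-modules of finite multiplicity:\\ Holonomicity and operations in residue characteristic zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a numerical definition of holonomicity for coadmissible $\w{\D}$-modules on smooth rigid analytic spaces over a discretely valued field of residue characteristic zero: the module should be weakly holonomic, and the multiplicities of its Banach completions should be bounded.

We prove that this condition is preserved by arbitrary inverse images, tensor products, duality, local cohomology and projective direct images. If the residue field is uncountable, it is equivalent to the overcoherence condition proposed by Ardakov, Bode and Wadsley. Over $\mathbb{C}((t))$, their condition therefore defines an abelian category of locally finite length which is stable under all these operations.
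\end{abstract}
\maketitle

\section{Introduction}
Let $K$ be a complete discretely valued field, with valuation ring $R$, uniformiser $\pi$ and residue field $k$. We assume that $k$ has characteristic zero, so that $K\cong k((\pi))$. On a smooth rigid analytic $K$-space $X$, Ardakov and Wadsley \cite{AW1} constructed a sheaf $\w{\D}_X$ of differential operators of infinite order, together with an abelian category of \emph{coadmissible} $\w{\D}_X$-modules.

In complex geometry, holonomicity is a condition on the size of a coherent $\D$-module. By theorems of Bernstein and Kashiwara (see \cite{Ka}), this condition forces all inverse images, tensor products and local cohomology modules to be coherent, and indeed holonomic. Ardakov, Bode and Wadsley \cite{ABW} defined the dimension of a coadmissible $\w{\D}_X$-module and called the modules of minimal dimension \emph{weakly holonomic}. They found that such modules can have infinite length and infinite-dimensional fibres. They then asked whether a better category is singled out by the following condition on a coadmissible module $\M$:
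\begin{itemize}
\item[$(**')$] $\underline{H}^i_Z(f^*\M)$ is coadmissible whenever $f\colon X'\to X$ is smooth, $Z\subset X'$ is a divisor and $i\geq0$.
\end{itemize}
This condition postulates finiteness. A theorem in the style of Bernstein and Kashiwara should deduce it from the size of $\M$, and we prove such a theorem here.

Let $M=\varprojlim M_n$ be a weakly holonomic module on the unit polydisc $\BB^d$, where $M_n$ is finitely generated over $K\langle x,\pi^n\partial\rangle$. Reducing a lattice in $M_n$ modulo $\pi$ gives a $d$-dimensional cycle $Z_n$ in $\Aa^{2d}_k$. We call $M$ \emph{bounded} if the degrees of the $Z_n$ are bounded. A coadmissible $\w{\D}_X$-module has \emph{finite multiplicity} if, locally on $X$, its direct image under some closed embedding into a polydisc is bounded.

\begin{MainThm}\label{A}
The modules of finite multiplicity form a Serre subcategory of the category of weakly holonomic $\w{\D}_X$-modules. It contains $\w{\D}_X\otimes_{\D_X}\N$ for every holonomic $\D_X$-module $\N$, and its objects have finite length if $X$ is quasi-compact. If $\M$ and $\M'$ have finite multiplicity, then the following are coadmissible and of finite multiplicity, for all $i$:
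\begin{enumerate}[(i)]
\item $\underline{H}^i_Z(\M)$ and $\mathrm{R}^ij_*(\M|_U)$, for any closed analytic subset $Z$ with complement $j\colon U\to X$;
\item the derived inverse images $\mathrm{L}_if^*\M$, for any morphism $f\colon Y\to X$ of smooth spaces;
\item the derived completed tensor products of $\M$ and $\M'$ over $\O_X$;
\item the dual $\mathbb{D}\M$;
\item the direct images of $\M$ under closed embeddings and, if $X=\PP^r\times X'$, under the projection to $X'$.
\end{enumerate}
\end{MainThm}
In particular, all derived fibres of $\M$ are finite-dimensional. Part (i) extends the case of integrable connections treated in \cite[\S10]{ABW}, and its proof does not use resolution of singularities.

\begin{MainThm}\label{B}
Every module of finite multiplicity satisfies $(**')$. If $k$ is uncountable, then every coadmissible module which satisfies $(**')$ has finite multiplicity.
\end{MainThm}
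Together, Theorems \ref{A} and \ref{B} answer the question of \cite{ABW} over $\mathbb{C}((t))$. No further condition is needed to obtain stability under duality and tensor products. Both theorems rest on the following special case.

\begin{MainThm}\label{C}
Let $M$ be a bounded module on $\BB^d$. Then $x_1\colon M\to M$ has closed image, and its kernel and cokernel are bounded coadmissible modules on $\BB^{d-1}$.
\end{MainThm}

The closest earlier work is in mixed characteristic. Bode \cite{Bo2} turned $(**')$ into a definition of holonomic complexes and proved stability under five of the six operations, leaving tensor products open. Sarrazola-Alzate \cite{SA} showed that the derived form of $(**')$ is preserved neither by duality nor by exterior products over a $p$-adic field. Reichardt \cite{Re} used uniform bounds on multiplicities to prove that completions of holonomic $\D$-modules have finite length, and the assertions of Theorem \ref{A} about completions and length follow his argument. On curves, Hallopeau \cite{Ha} obtained a category of finite length from characteristic cycles. The main new point here is that a bound on multiplicities, with no underlying $\D$-module given, implies that the operations preserve coadmissibility.

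Our results do not settle Bode's problem in mixed characteristic. In fact Theorem \ref{A} is false there, because of Liouville numbers (see section \ref{examples}). We also do not decide whether every module of finite multiplicity is the completion of a holonomic $\D$-module.

We have no finite order presentation from which to extract a $b$-function. Instead, we attach a cycle to each box $\{|x_i|\leq r_i,\ |\partial_i|\leq\rho_i\}$ with $r_i\rho_i>1$. Neighbouring cycles are related by Gr\"obner degenerations. We show that if the $Z_n$ have bounded degree, then the cycles stabilise in other directions too. This is in the spirit of Stoll's theorem \cite{St} that analytic sets of minimal volume growth are algebraic. Following the cycles to boxes with $r_1\rho_1=1$, we reach modules over an ordinary Weyl algebra, and find a $b$-function there.

\subsection*{Structure of the paper}
In section 2, we define the cycles and describe how they vary.

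In section 3, we introduce bounded modules and prove a finiteness theorem for their cycles.

In section 4, we show that certain exponents are constant.

In sections 5 and 6, we prove Theorem \ref{C}, treating first coadmissibility and then boundedness.

In sections 7 and 8, we deduce Theorems \ref{A} and \ref{B}. Section 9 contains examples.

\subsection*{Convention}
Rigid spaces are smooth, quasi-separated and equidimensional. We fix an isomorphism $R\cong k[[\pi]]$. A statement is cited by the number of its subsection.

\subsection*{Notation}
We write $\BB^d=\Sp K\langle x_1,\dots,x_d\rangle$ and $D=\w{\D}(\BB^d)$, and identify a coadmissible $D$-module $M$ with the sheaf $\Loc M$. A prime refers to the variables with indices $2,\dots,d$; thus $x'=(x_2,\dots,x_d)$ and $D'=\w{\D}(\BB^{d-1})$. The dimension of a point $\eta$ of a scheme is that of its closure $\overline{\eta}$.

\section{Characteristic cycles}
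\subsection{Recollections}\label{recall}
We use the following facts.
\begin{enumerate}[(a)]
\item Let $X$ be affinoid and $\L$ a free Lie lattice in its module of vector fields. Then $\w{\D}(X)\to\widehat{U(\L)}_K$ is flat on both sides, and so is the restriction from $\widehat{U(\L)}_K$ to the corresponding algebra on an $\L$-accessible subdomain. Every affinoid subdomain is $\pi^n\L$-accessible for large $n$ \cite[Theorems 4.8, 6.6, 6.7, Proposition 7.6]{AW1}.
\item If $M$ is weakly holonomic on $\BB^d$, then $\Ext^j_D(M,D)=0$ for $j\neq d$ \cite[\S7.3]{ABW}. These groups commute with passage to the Banach completions of $D$ \cite[Lemma 8.4]{ST}.
\item If $\iota\colon Y\to X$ is a closed embedding of codimension $c$, then $\iota_+$ is an equivalence onto the coadmissible modules supported on $Y$ \cite[Theorem A]{AW2}, and it respects weak holonomicity \cite[Lemma 7.1]{ABW}. Up to side-changing, its inverse $\iota^\natural$ takes the sections killed by the ideal of $Y$. In local coordinates,
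\[(\iota_+\N)(V)=\w{K[\partial_1,\dots,\partial_c]}\ho_K\N(V\cap Y).\]
The Koszul complex therefore gives $\O_Y\otimes^{\mathbb{L}}_{\O_X}\iota_+\N\cong\N[c]$.
\item For $g\in\O(X)$, let $j$ be the inclusion of $\{g\neq0\}$ and put $\M(*g)=j_*j^*\M$; essential singularities are allowed. For coadmissible $\M$, the higher cohomology of $\M$ on $V\cap\{g\ne0\}$ vanishes for affinoid $V$ \cite[Proposition 10.1]{ABW}. In particular $\M\mapsto\M(*g)$ is exact.
\end{enumerate}

\begin{lem}
In the situation of (c), $\N(*g)$ is coadmissible if and only if $(\iota_+\N)(*g)$ is. In that case $\iota_+(\N(*g))\cong(\iota_+\N)(*g)$.
\end{lem}
\begin{proof}
We have $\M(*g)(V)=\varprojlim\M(V(\pi^n/g))$, and the formula in (c) commutes with this limit. This gives one implication and the isomorphism. The other implication holds because $\iota^\natural$ commutes with $j_*j^*$.
\end{proof}

\subsection{Weights}\label{weights}
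A \emph{weight} is a vector $w\in\mathbb{R}^{2d}$ such that $w_i\leq0$ and $\nu_i:=w_i+w_{d+i}\geq0$ for $1\le i\leq d$. It is \emph{interior} if all $\nu_i>0$. Expand $P\in D$ in the monomials $\pi^nx^\alpha\partial^\beta$, with coefficients in $k$, and give such a monomial the degree $\langle w,(\alpha,\beta)\rangle-n$. Let $\deg_wP$ be the largest degree occurring in $P$, and let $D_w$ be the completion of $D$ for the resulting norm.

The \emph{initial form} $\ini_wP$ is obtained from the terms of largest degree by substituting $1$ for $\pi$ and $\xi_i$ for $\partial_i$. It lies in the $k$-algebra $\overline{D}_w$ on generators $x_i,\xi_i$, in which $[\xi_i,x_i]=1$ if $\nu_i=0$ and all other pairs commute. Initial forms are multiplicative. If $I$ is a submodule of a finite free module, $\ini_wI$ denotes the span of the initial forms of its elements.

If $w$ is integral, the unit ball $D_w^\circ$ is topologically generated by the elements $\pi^{w_i}x_i$ and $\pi^{w_{d+i}}\partial_i$, and $D^\circ_w/\pi=\overline{D}_w$. The polydisc $\{|\pi^{w_i}x_i|\leq1\}$ is accessible for the lattice spanned by the $\pi^{w_{d+i}}\partial_i$. Hence $D_w$ is flat over $D$. When $w$ is only rational, we tacitly adjoin a root of $\pi$ to reduce to the integral case. This changes neither $k$ nor $\ini_wI$.

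For a coadmissible module $M$, put $M_w=D_w\otimes_DM$. All the weights we need have the form
\[(-t,0,\dots,0;\ a,b,\dots,b),\]
and we then write $D(t,a,b)$ and $M(t,a,b)$. We abbreviate $D_s=D(0,s,s)$ and $M_s=M(0,s,s)$.

\subsection{Reductions}\label{reductions}
Let $w$ be rational. A \emph{reduction} of a finitely generated $D_w$-module is a module $G=L/\pi L$, where $L$ is a finitely generated $D_w^\circ$-lattice. An invariant which is additive in exact sequences takes the same value on all reductions.

We need two results on filtered rings. The first is that, over a complete filtered ring with Auslander regular graded ring, the grade of a module is that of its graded module, and a pure module has a good filtration with pure graded module \cite[\S3]{Bj}. In particular, $M$ is weakly holonomic if and only if the reductions of $M_n$ have dimension at most $d$ for all large $n$.

The second is Gabber's theorem \cite{Ga}. Let $A$ be a flat $\QQ[\tau]/\tau^2$-algebra with $A/\tau$ commutative and Noetherian, and let $L$ be a finitely generated $A$-module which is flat over $\QQ[\tau]/\tau^2$. Then the minimal primes of the support of $L/\tau L$ are closed under the bracket $\tau^{-1}[-,-]$. We apply this to $D_w^\circ/\tau^2$ with $\tau=\pi^{\min\nu_i}$. For example, it shows that the reductions of any non-zero finitely generated $D_s$-module, $s>0$, have dimension at least $d$.

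\begin{defn}
If $M$ is weakly holonomic and $w$ is rational and interior, $Z_w=Z_w(M)$ is the $d$-dimensional cycle in $\Aa^{2d}_k$ of a reduction of $M_w$. We also write $Z(t,a,b)$ and $Z_s$.
\end{defn}

\begin{prop}
Let $M$ be weakly holonomic and $w$ rational.
\begin{enumerate}[(i)]
\item $M_w$ has a \emph{pure} reduction, that is, one whose non-zero submodules all have dimension $d$.
\item If $\nu_1=\dots=\nu_d>0$, the components of $Z_w$ are Lagrangian.
\item If $\nu_1>\nu_2=\dots=\nu_d>0$, no component of $Z_w$ dominates the $(x_1,\xi_1)$-plane.
\end{enumerate}
\end{prop}
\begin{proof}
By flatness and \ref{recall}(b), $\Ext^j_{D_w}(M_w,D_w)=0$ for $j\neq d$. So $M_w$ is zero or pure of grade $d$, which gives (i). Part (ii) is Gabber's theorem. In (iii), the bracket is the standard one in $x',\xi'$, with $x_1,\xi_1$ central. The generic fibre of a dominant component would be a coisotropic subvariety of $\Aa^{2d-2}$ of dimension $d-2$, which is impossible.
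\end{proof}

\subsection{Varying the weight}\label{vary}
For $v\in\QQ^{2d}$, let $\ini_v$ denote the part of top degree for the grading of the monomials in $x,\xi$ defined by $v$. The next lemma is an analytic form of the local description of Gr\"obner fans; compare \cite{MR} and, for Tate algebras, \cite{VV}.

\begin{lem}
Let $I$ be a submodule of $D_n^r$, let $w$ be a weight with all entries less than $n$, and let $v\in\QQ^{2d}$. For all small $\epsilon>0$ such that $w+\epsilon v$ is a rational interior weight,
\[\ini_{w+\epsilon v}I=\ini_v\ini_wI.\]
\end{lem}
\begin{proof}
Let $u=\max(v,0)$, taken entrywise, and choose a monomial well-order refining $u$. The module $\ini_wI$ is graded by $w$-degree modulo $\ZZ$, and each of its homogeneous elements is an initial form. So there are $g_1,\dots,g_m\in I$ such that the $f_i=\ini_wg_i$ form a Gr\"obner basis of $\ini_wI$. Put $w^+=w+\delta u$, with $\delta>0$ so small that $\ini_{w^+}g_i=\ini_uf_i$ for all $i$.

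Call a monomial standard if it is not a leading monomial of $\ini_wI$. Define a $K$-linear map $\Phi$ which fixes the standard monomials and sends every other monomial to an element $cx^\alpha\partial^\beta g_i$, $c\in K$, having that monomial as its leading term. For each of the weights $w$ and $w^+$, the degree-preserving part of $\Phi$ is unitriangular for the well-order, and the rest lowers degrees by a fixed positive amount. Hence $\Phi$ is an isometric automorphism of both $D_w^r$ and $D_{w^+}^r$.

No non-zero element of the closure $I^+$ of $I$ in $D^r_{w^+}$ involves only standard monomials, as one sees from its $w$-initial form. Applying $\Phi^{-1}$, we can therefore write every $P\in I^+$ as
\begin{equation}\label{division}
P=\sum Q_ig_i,\qquad Q_i\in D_{w^+},\qquad \deg_wQ_ig_i\leq\deg_wP.
\end{equation}

Enlarge the family $(g_i)$ until the $f_i$ generate the Rees module of $\ini_wI$ for the $v$-filtration. Then the $\ini_vf_i$ generate $\ini_v\ini_wI$, and their syzygies are generated by the $v$-initial forms of finitely many homogeneous syzygies of the $f_i$. By (\ref{division}), each of these lifts to a syzygy of the $g_i$ over $D_{w^+}$.

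For small $\epsilon$, the weight $w'=w+\epsilon v$ satisfies $w'\leq w^+$, and $\ini_{w'}=\ini_v\ini_w$ on the $g_i$ and on the lifted syzygies. This gives the inclusion $\supseteq$. Conversely, let $0\ne P=\sum Q_ig_i\in I$. As long as $\max\deg_{w'}Q_ig_i>\deg_{w'}P$, we can lower this maximum by subtracting a combination of the lifted syzygies. Since $w'$ is rational, the process stops. Then $\ini_{w'}P$ is a combination of the $\ini_vf_i$.
\end{proof}

If $C\subset\Aa^{2d}$ is irreducible of dimension $d$ with ideal $\mathfrak{p}$, let $\ini_vC$ be the cycle defined by $\ini_v\mathfrak{p}$, and extend by linearity. This is the specialisation of $C$ in the Rees family. So if a module of dimension at most $d$ has cycle $Z$, its graded module for a good $v$-filtration has cycle $\ini_vZ$. We call $Z$ \emph{$v$-homogeneous} if the ideals of its components are; in that case $\ini_{\pm v}Z=Z$. A given cycle has only finitely many degenerations $\ini_vZ$, by finiteness of the Gr\"obner fan of a homogenised ideal \cite{MR}.

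\begin{prop}
Let $M$ be weakly holonomic.
\begin{enumerate}[(i)]
\item Let $w,w'$ be rational interior weights and $v=w'-w$. The segment $[w,w']$ has a rational subdivision $w=u_0,\dots,u_l=w'$ such that
\[\ini_vZ_{u_{j-1}}=Z_u=\ini_{-v}Z_{u_j}\quad\text{for all rational }u\in(u_{j-1},u_j).\]
\item Let $w$ be integral, let $G$ be a reduction of $M_w$, and suppose that $w+\epsilon v$ is interior for small $\epsilon>0$. Then $\gr_vG$ has cycle $Z_{w+\epsilon v}$ for small rational $\epsilon>0$.
\end{enumerate}
\end{prop}
\begin{proof}
Write $M_n=D_n^r/I$ for a large $n$. Then $\overline{D}_u^r/\ini_uI$ is a reduction of $M_u$, so (ii) follows from the Lemma. For (i), apply the Lemma at every real point of the segment and use compactness. At an irrational point $u$, the module $\ini_uI$ is $v$-homogeneous, so nothing changes there.
\end{proof}
From now on all weights are rational.

\section{Bounded modules}
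\subsection{Weighted degrees}\label{wdeg}
Let $F$ be a field of characteristic zero and $v\in\QQ_{>0}^m$. For $C\subset\Aa^m_F$ irreducible of dimension $q$, put
\[\deg_vC=\lim_{n\to\infty}q!\,n^{-q}\dim_FF[C]_{\leq n},\]
where $F[C]$ is filtered by $v$-degree. We extend this linearly to effective $q$-cycles. For $v=(1,\dots,1)$ it is the usual degree.

\begin{lem}\leavevmode
\begin{enumerate}[(i)]
\item $\deg_v\ini_{-v}C\leq\deg_vC=\deg_v\ini_vC$, and the inequality is strict unless $C$ is $v$-homogeneous.
\item If $v\leq v'\leq\lambda v$, then $\lambda^{-q}\deg_vC\leq\deg_{v'}C\leq\deg_vC$.
\item Cycles of bounded degree give only finitely many functions $\tau\mapsto\deg_{(\tau,1,\dots,1)}C$.
\end{enumerate}
\end{lem}
\begin{proof}
For (i), scale $v$ to be integral and pull back along $(z_i)\mapsto(z_i^{v_i})$. This reduces us to $v=(1,\dots,1)$. The inequality then says that the multiplicity of a variety at the origin is at most its degree, with equality only for cones. Part (ii) is clear.

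For (iii), pass to a monomial initial ideal for an order refining $(\tau,1,\dots,1)$. This preserves the weighted degree and does not raise the usual degree. So the value at $\tau$ is $\alpha+\beta/\tau$ for some non-negative integers with $\alpha+\beta\leq\deg C$. By (ii), our function extends continuously to real $\tau>0$. Two of the functions $\alpha+\beta/\tau$ cross at most once, so only finitely many continuous functions can be assembled from them.
\end{proof}

\subsection{Monotonicity}\label{mono}
Let $M$ be weakly holonomic. Divide the $2d$ coordinates into two groups, so that $\Aa^{2d}=S\times\Aa^m$; we call $S$ the \emph{base}. For $\eta\in S$, let $Z^\eta$ be the part of a cycle $Z$ whose generic points lie over $\eta$. We view it as a cycle in $\Aa^m_{k(\eta)}$ and compute its degrees there. Let $Z^{>i}$ be the part of $Z$ lying over points of dimension greater than $i$.

\begin{lem}
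Let $[w,w']$ be a segment of interior weights whose direction $v$ is zero on the base coordinates and positive on the others. If $\dim\eta=i$, then
\[\deg_vZ_w^\eta\leq\deg_vZ_{w'}^\eta+\sum_u\deg_v\bigl(\ini_{-v}Z_u^{>i}\bigr)^\eta,\]
where $u$ runs over the finitely many points of $(w,w']$ at which $Z_u^{>i}$ is not $v$-homogeneous. The inequality is strict if $Z_u^\eta$ is not $v$-homogeneous for some $u\in(w,w']$.
\end{lem}
\begin{proof}
Degeneration commutes with localisation on the base, so
\begin{equation}\label{rule}
(\ini_{\pm v}Z)^\eta=\ini_{\pm v}(Z^\eta)+(\ini_{\pm v}Z^{>i})^\eta .
\end{equation}
With the notation of Proposition \ref{vary}(i), Lemma \ref{wdeg}(i) gives
\[\deg_vZ^\eta_{u_{j-1}}\leq\deg_vZ_u^\eta\leq\deg_vZ^\eta_{u_j}+\deg_v(\ini_{-v}Z^{>i}_{u_j})^\eta .\]
The second inequality is strict unless $Z^\eta_{u_j}$ is homogeneous. Now sum over $j$.
\end{proof}

\begin{cor}
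Suppose in addition that $Z_w^{>i}=Z_{w'}^{>i}$.
\begin{enumerate}[(i)]
\item $Z_u^{>i}$ is $v$-homogeneous and independent of $u\in[w,w']$.
\item If $\dim\eta=i$ and $\deg_vZ_w^\eta=\deg_vZ^\eta_{w'}$, then $Z^\eta_{w'}=\ini_v(Z_w^\eta)$.
\end{enumerate}
\end{cor}
\begin{proof}
Suppose that $Z_u^\zeta$ is inhomogeneous for some $u\in(w,w']$, and take $\dim\zeta$ maximal. The Lemma gives $\deg_vZ_w^\zeta<\deg_vZ_{w'}^\zeta$, so $\dim\zeta\leq i$. With Proposition \ref{vary}(i), this proves (i). In (ii), the Lemma shows that $Z_u^\eta$ is homogeneous on $(w,w']$, and we conclude by (\ref{rule}).
\end{proof}

\subsection{Definition and basic properties}\label{bounded}
\begin{defn}
A coadmissible $D$-module $M$ is \emph{bounded} if it is weakly holonomic and $\sup_{n\geq1}\deg Z_n(M)<\infty$.
\end{defn}
Take $S=\Spec k[x]$ as base, and put $\delta_i(Z)=\sum_{\dim\eta=i}\deg\overline{\eta}\cdot\deg Z^\eta$.

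\begin{prop}
For a weakly holonomic module $M$, the following are equivalent:
\begin{enumerate}[(i)]
\item $M$ is bounded;
\item $\sum_{i>0}\delta_i(Z_s)$ is bounded along some sequence $s\to\infty$;
\item $Z_s$ is independent of $s$ for large $s$.
\end{enumerate}
\end{prop}
\begin{proof}
Intersecting with $i$ general hyperplanes in $x$ and $d-i$ in $\xi$ shows that $\delta_i(Z)\leq\deg Z$. So (i) implies (ii), and clearly (iii) implies (i).

Assume (ii), and pass to a subsequence on which each $\delta_i$, $i>0$, is constant. Let $s<s'$ belong to it. Suppose that $Z^\eta_u$ is not conic for some $u\in(s,s']$, with $i=\dim\eta$ maximal. A component over a closed point is a whole fibre, so $i>0$. Lemma \ref{mono} now gives $\delta_i(Z_s)<\delta_i(Z_{s'})$, a contradiction. Hence all these $Z_u$ are conic, and (iii) follows.
\end{proof}

\begin{lem}\leavevmode
\begin{enumerate}[(i)]
\item Bounded modules form a Serre subcategory, and have finite length.
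\item Boundedness is preserved by automorphisms of $R\langle x\rangle$, by duality, and by exterior products $M\boxtimes N=M\ho_KN$.
\item If $\gamma\colon\BB^d\to\BB^{d+1}$ is the graph of $g\in R\langle x\rangle$, then $M$ is bounded if and only if $\gamma_+M$ is.
\item The completion of a holonomic $\D(\BB^d)$-module is bounded.
\end{enumerate}
\end{lem}
\begin{proof}
(i) The cycles are additive, and the eventual value of $Z_s$ vanishes only for $M=0$.

(ii) An automorphism acts on all the $Z_n$ through a single automorphism of $T^*\Aa^d_k$, so we can use the Proposition. If $L\subset M_n$ is a lattice with reduction $G$, then $\Ext^d(L,D_n^\circ)/\pi$ embeds in $\Ext^d(G,\overline{D}_n)$, which has the same cycle as $G$. Thus $\deg Z_n(\mathbb{D}M)\leq\deg Z_n(M)$. Finally, a tensor product of reductions of $M_n$ and $N_n$ is a reduction of $(M\boxtimes N)_n$.

(iii) After an automorphism, $\gamma_+M=\w{K[\partial]}\boxtimes M$.

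(iv) We may assume that the module is $\D(\BB^d)/I$. The graded ideal $J=\gr I\cap R\langle x\rangle[\xi]$ has $R$-flat quotient, so its reduction $\overline{J}$ defines a scheme of dimension at most $d$. Choose finitely many $P\in I$ whose symbols generate $J$. For large $s$, $\ini_sP$ depends only on the symbol of $P$, so $\ini_sI\supseteq\overline{J}$.
\end{proof}

\subsection{Unequal levels}\label{unequal}
\begin{thm}
Let $M$ be bounded. There is a number $B$ such that the cycles $Z(0,a,b)$ with $a,b\geq B$ form a finite set.
\end{thm}
\begin{proof}
Take $S=\Spec k[x]$ as base, and write $Z_\infty$ for the eventual value of $Z_s$. We prove the assertion for $Z^{>i}$ by descending induction on $i$, the case $i=d$ being trivial. Suppose that $Z^{>i}$ takes at most $m$ values in the region $a,b\geq B$. Choose an effective cycle $Z_{\mathrm{err}}$ which is at least as large as each of the finitely many degenerations of these values.

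Join a point $(a,b)$ of the region to $(s,s)$, where $s$ is so large that $Z_s=Z_\infty$ and that the direction $v$ of the segment can be scaled to have its $\xi$-entries in $[1,2]$. By Corollary \ref{mono}(i), an inhomogeneous value of $Z^{>i}$ occurs at most once on the segment. So Lemma \ref{mono} and Lemma \ref{wdeg}(ii) give
\[2^{-d}\deg Z(0,a,b)^\eta\leq\deg Z_\infty^\eta+m\deg Z_{\mathrm{err}}^\eta\qquad(\dim\eta=i).\]
Thus only finitely many $\eta$ of dimension $i$ occur, and they occur with bounded degree.

Suppose that $Z^{>i-1}$ takes infinitely many values however large we make $B$. Then there are weights $w_1,w_2,\dots$, with both $a$ and $b$ strictly increasing, at which these values are pairwise distinct. By Lemma \ref{wdeg}(iii), after passing to a subsequence, neither $Z^{>i}_{w_j}$ nor any of the functions $\tau\mapsto\deg_{(\tau,1,\dots,1)}Z^\eta_{w_j}$ with $\dim\eta=i$ depends on $j$. Corollary \ref{mono}(ii), applied to $[w_1,w_j]$, shows that each $Z_{w_j}^\eta$ is a degeneration of $Z_{w_1}^\eta$. There are only finitely many of those, a contradiction.
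\end{proof}

\begin{cor}
For fixed $b\geq B$ and large $a$, the cycle $Z(0,a,b)$ is independent of $a$ and homogeneous in $\xi_1$.
\end{cor}
\begin{proof}
Some value is taken for arbitrarily large $a$. Apply Corollary \ref{mono}(i) with $i=-1$ and with all coordinates except $\xi_1$ in the base.
\end{proof}

\section{Constancy of exponents}
\subsection{Lagrangian coordinates}\label{lagr}
By \emph{Lagrangian coordinates} on the symplectic space $\Aa^{2n}_k$ we mean $n$ linearly independent, Poisson commuting linear forms $y=(y_1,\dots,y_n)$. They extend to a symplectic basis $y,y^*$. For $n=d-1$, we lift linear forms to $D'_b$ by $x_i\mapsto x_i$, $\xi_i\mapsto\pi^b\partial_i$. The lifts satisfy $[y_i^*,y_j]=\pi^b\delta_{ij}$ and $[y_i,y_j]=[y_i^*,y_j^*]=0$.

\begin{lem}
Let $C\subset\Aa_k^{2n}$ be irreducible of dimension at most $n$. General Lagrangian coordinates define a finite map $C\to\Aa^n$, which has degree $\deg C$ if $\dim C=n$.
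\end{lem}
\begin{proof}
The symplectic group is transitive on the hyperplane at infinity $\PP^{2n-1}$. The centre of projection and the boundary of $C$ both have dimension at most $n-1$, so a general translate of the first misses the second.
\end{proof}

\subsection{Residues}\label{exponents}
The exponents of an integrable connection along a divisor are constant. We adapt the classical proof of this, by residues of traces, to exponents which are only known modulo $\pi$. Let $\ell$ be a finite extension of $k(y)$, and put $E^\circ=\ell((x))[[\pi]]$ and $E=E^\circ[1/\pi]$.

\begin{lem}
Let $W$ be a finite-dimensional $E$-vector space with commuting operators $\theta,\nabla_j$ which satisfy the Leibniz rule for $x\,\partial/\partial x$ and $\partial/\partial y_j$ respectively. Suppose that $\vartheta=\pi^\nu\theta$, with $\nu\geq0$, preserves an $E^\circ$-lattice, and has an eigenvector with eigenvalue $\lambda\in\ell$ on its reduction. Then $\lambda$ is algebraic over $k$.
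\end{lem}
\begin{proof}
If $W$ is filtered by $\theta$-stable subspaces, one of the quotients inherits the hypothesis on $\vartheta$. So we may assume that $W$ is simple for the action of $\theta$ and the $\nabla_j$. Let $W'$ be a simple $\theta$-submodule, and let $W''$ be the largest $\theta$-submodule all of whose composition factors are isomorphic to $W'$. The map $W''\to W/W''$ induced by $\nabla_j$ is $E$-linear and commutes with $\theta$, so it is zero. Hence $W''=W$. In particular, $W'$ has a lattice as in the statement.

Let $\res W\in\ell((\pi))$ be the coefficient of $x^0$ in the trace of a matrix of $\theta$. A change of basis alters it by an integer. Taking traces in $[\theta,\nabla_j]=0$ shows that $\res W$ is killed by every $\partial/\partial y_j$. Modulo $\ZZ$ it is a positive multiple of $\res W'$, so the same holds for $\res W'$.

In the reduction $\overline{W'}$, choose a maximal $\vartheta$-stable subspace $W_1$ on which $\vartheta$ has a triangular matrix with all diagonal entries $\lambda$. Then $W_1\neq0$, and $\vartheta-\lambda$ is injective on $W_2=\overline{W'}/W_1$. It is therefore bijective: for $\nu>0$ it is linear, and for $\nu=0$ we use that a connection over $\ell((x))$ has index zero. Consequently $\varphi\mapsto\vartheta\varphi-\varphi\vartheta$ is bijective on $\mathrm{Hom}(W_1,W_2)$. The obstruction to lifting a stable direct summand with reduction $W_1$ from $E^\circ/\pi^n$ to $E^\circ/\pi^{n+1}$ lies in the cokernel of this map. So $W_1$ lifts, and $W_2=0$ because $W'$ is simple.

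In a suitable basis we now have $\pi^\nu\res W'\equiv\lambda\dim W'$ modulo $\pi$. Thus $\partial\lambda/\partial y_j=0$ for all $j$.
\end{proof}

\begin{prop}
Let $M$ be weakly holonomic, let $G$ be a reduction of $M(t,a,b)$ with $a\geq t\geq0$ and $b>0$, and let $y$ be Lagrangian coordinates in $x',\xi'$. Let $\beta\in k(y)[T]$ be monic and irreducible. If $\beta(x_1\xi_1)$ is not injective on $k(y,x_1)\otimes_{k[y,x_1]}G$, then $\beta\in k[T]$.
\end{prop}
\begin{proof}
Write $G=L/\pi L$, put $x=\pi^{-t}x_1$, and let $\ell$ be a splitting field of $\beta$. Let $W^\circ$ be the $\pi$-adic completion of $E^\circ\otimes_{R\langle y,x\rangle}L$. It has no $\pi$-torsion, by flatness. Its reduction $\ell((x))\otimes G$ is finite-dimensional, as $\dim G\leq d$. By the Leibniz rule, $\theta=x_1\partial_1$ and $\nabla_j=\pi^{-b}y_j^*$ extend to $W^\circ[1/\pi]$, and $\pi^{a-t}\theta$ induces $x_1\xi_1$ on the reduction. Some root of $\beta$ is an eigenvalue of this operator, so it is algebraic over $k$ by the Lemma.
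\end{proof}

\section{Restriction to a hyperplane: Coadmissibility}
In this section $M$ is bounded, and $B>0$ is as in Theorem \ref{unequal}.

\subsection{The cycles near the hyperplane}\label{near}
Fix an integer $b\geq B$. We now take $S=\Spec k[x',\xi']$ as base, and write $x,\xi$ for the remaining coordinates $x_1,\xi_1$. A component over $\eta$ is a point, a curve or the whole of $\Aa^2_{k(\eta)}$, according as $\dim\eta$ is $d$, $d-1$ or $d-2$.

\begin{prop}
There are a finite set $\Sigma\subset S$ of points of dimension $d-1$, and numbers $e$ and $t_1$, such that the following hold for $a>t\geq t_1$.
\begin{enumerate}[(i)]
\item Every component of $Z(t,a,b)$ lies over a point of $\Sigma$ or is contained in $\{x=\xi=0\}$.
\item For $\eta\in\Sigma$, $Z(t,a,b)^\eta$ is the divisor of a polynomial $F^\eta_{t,a}\in k(\eta)[x,\xi]$ of degree at most $e$.
\item If $a-t\leq b$, then $F^\eta_{t,a}$ is a monomial times a polynomial in $x\xi$.
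\end{enumerate}
\end{prop}
\begin{proof}
By Corollary \ref{unequal}, $Z(0,a,b)$ is constant and homogeneous in $\xi$ for $a\geq a_0$, say. We work in the region $0\leq t<a$, $a\geq a_0$.

\emph{Step 1: points.} Let $\dim\eta=d$. The last term of (\ref{rule}) is then zero. Degeneration in the direction of decreasing $t$ sends a point $(p,q)$ to $(0,q)$. Degeneration in the opposite direction keeps the points with $p=0$ and discards the others. So the image of $Z^\eta$ on the $\xi$-line can only grow as $t$ decreases. At $t=0$ it is supported at $\xi=0$, and hence it always is.

It follows that $H_t=Z(t,a,b)^{>d-1}$ is homogeneous in $\xi$, and so independent of $a$. The integer $\sum_\eta\deg H_t^\eta$ is non-increasing in $t$, and drops just after each $t$ for which $H_t\not\subset\{x=\xi=0\}$. There are thus finitely many such exceptional $t$. Choose $t_0\geq a_0$ larger than all of them.

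\emph{Step 2: degrees of curves.} Let $\dim\eta=d-1$. Apply Lemma \ref{mono} to the segment from $(t,a)$ to $(0,a+t)$, whose direction $v$ gives $x$ and $\xi$ weight $1$. We obtain
\[\deg Z(t,a,b)^\eta\leq\deg Z(0,a_0,b)^\eta+\sum_{\tau\text{ exceptional}}\deg(\ini_{-v}H_\tau)^\eta .\]
This provides $\Sigma$ and $e$, and proves (ii).

\emph{Step 3: shapes of curves.} For $t\geq t_0$, the cycle $H_t$ is homogeneous for every grading of $x,\xi$. So the last term of (\ref{rule}) vanishes for $\eta\in\Sigma$, in any direction $v$. On a subdivided segment in this region, the top $v$-homogeneous part of $F^\eta_{u_{j-1}}$ is therefore proportional to the bottom part of $F^\eta_{u_j}$. If the polynomials at the two ends have the same Newton polygon, comparing $v$-degrees shows that they are $v$-homogeneous.

Suppose that (iii) fails at points $p_1,p_2,\dots$ going to infinity in the strip $a-t\leq b$. We may assume that $\eta$ and the Newton polygon of $F^\eta_{p_j}$ are independent of $j$. Then $F^\eta_{p_1}$ is homogeneous for the directions of all the segments $[p_1,p_j]$. These converge to the direction which gives $x,\xi$ the weights $-1,1$. So $F_{p_1}^\eta$ is homogeneous for that grading, a contradiction. This proves (iii) for some $t_1\geq t_0$.

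\emph{Step 4: planes.} Let $t\geq t_1$. We claim that no component over $\eta\in\Sigma$ dominates the $(x,\xi)$-plane over $k$. For $a-t>b$ this is Proposition \ref{reductions}(iii). For $a-t\leq b$, part (iii) shows that, on the component, either $x\xi=0$, or $x\xi$ is algebraic and $x$ is transcendental over $k(\eta)$. In the second case, choose $y$ with $k(\eta)$ finite over $k(y)$, using Lemma \ref{lagr}. Proposition \ref{exponents}, applied to the minimal polynomial of $x\xi$ over $k(y)$, shows that $x\xi$ is algebraic over $k$. This proves the claim.

So every component other than those of the form $\Aa^2\times\overline{\zeta}$ lies in $C\times S$ for a plane curve $C$ over $k$. The same is then true of its degenerations. Hence the sum of the components $\Aa^2\times\overline{\zeta}$ is independent of $a$. It vanishes for $a-t>b$ by Proposition \ref{reductions}(iii), which proves (i).
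\end{proof}

\subsection{A $b$-function}\label{bfunction}
\begin{prop}
For every integer $a>t_1$, the kernel and cokernel of $x_1$ on $M(a,a,b)$ are $D'_b$-modules of length at most $e|\Sigma|$.
\end{prop}
\begin{proof}
Let $G=L/\pi L$ be a pure reduction of $M(a,a,b)$. It is a module over $A_1\otimes k[S]$, where $A_1$ is the Weyl algebra on $x,\xi$. Its support in $S$ has dimension at most $d-1$, because $\dim G\leq d$ and a Weyl algebra has no non-zero finite-dimensional modules.

Let $v=(v_x,v_\xi)$ satisfy $v_x+v_\xi>0$. By Proposition \ref{vary}(ii), the cycle of $\gr_vG$ is one of the cycles in Proposition \ref{near}(iii). All of its components lie over $\Sigma$. Taking $v=(0,1)$, we see that the kernel of
\[G\longrightarrow\bigoplus_{\eta\in\Sigma}G_\eta\]
has dimension less than $d$. So this map is injective, by purity. Moreover, $G_\eta$ has length at most $e$, and its composition factors are holonomic modules over $A_1\otimes k(\eta)$.

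The polynomial defining the cycle of $\gr_vG_\eta$ is homogeneous for both $v$ and $(-1,1)$, so it is a monomial. For $v_x=0$, this says that the composition factors have no singularity on $\mathbb{G}_m$. For $v_x<0$ and $v_x>0$, it says that their Newton polygons have no non-zero slopes at $0$ and $\infty$, so that they are regular there (see \cite{Ma}). Hence $\theta=x\xi$ acts locally finitely on them, and their $k(\eta)[x]$-torsion is supported at $x=0$.

Choose $y$ with $k(\eta)$ finite over $k(y)$. Then $G_\eta$ is a direct factor of $k(y)\otimes_{k[y]}G$, on which $\theta$ is locally finite over $k(y)$. On its $k(y)[x]$-torsion submodule the eigenvalues of $\theta$ are integers. On the quotient they are algebraic over $k$, by Proposition \ref{exponents}. We conclude that \emph{every element of $G$ is killed by $\beta(\theta)$ for some non-zero $\beta\in k[T]$.}

Now $\xi^n\beta(\theta)\equiv\beta(n)\xi^n$ modulo $xA_1$, and $\beta(n)\in k^\times$ for large $n$. So $G/xG$ is finitely generated over $k[S]$. So is $G[x]=\ker(x|G)$, since $\bigoplus_n\xi^nG[x]$ is a submodule of the Noetherian module $G$. Both are supported on the closure of $\Sigma$. The only simple $\theta$-finite modules over $A_1\otimes k(\eta)$ on which $x$ is not bijective are $k(\eta)[x]$ and $k(\eta)[\xi]$. Hence $G/xG$ and $G[x]$ have length at most $e$ at each $\eta\in\Sigma$.

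Lift $x$ to $\tilde{x}=\pi^{-a}x_1$. The reduction of $L/\tilde{x}L$ is $G/xG$, and that of $\ker(\tilde{x}|L)$ embeds in $G[x]$. As $L$ and $\ker(\tilde{x}|L)$ are complete, both modules are finitely generated over the unit ball of $D'_b$. The bound on the lengths follows, since the reductions of a non-zero finitely generated $D'_b$-module have dimension at least $d-1$.
\end{proof}

\subsection{Passage to the limit}\label{limit}
The following lemma is standard in the theory of Kiehl's finiteness theorem.

\begin{lem}
Let $A\to A'$ be a flat continuous morphism of Noetherian Banach algebras. Let $C^\bullet$ be a bounded above complex of topologically free Banach $A$-modules with finitely generated cohomology. Then its differentials have closed image, and $\mathrm{H}^i(A'\ho_AC^\bullet)=A'\otimes_A\mathrm{H}^i(C^\bullet)$.
\end{lem}
\begin{proof}
Choose a quasi-isomorphism to $C^\bullet$ from a bounded above complex of finite free modules. By the open mapping theorem its cone splits continuously, so it is a homotopy equivalence.
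\end{proof}

\begin{thm}
Let $Y=\{x_1=0\}$ and $\M=\Loc M$. There are coadmissible $\w{\D}_Y$-modules $\N^0,\N^1$ such that, for every affinoid subdomain $V\subset\BB^d$, there is a natural strictly exact sequence
\[0\to\N^0(V\cap Y)\to\M(V)\xrightarrow{x_1}\M(V)\to\N^1(V\cap Y)\to0.\]
For integers $b\geq B$ and $a\gg b$, we have $D'_b\otimes_{D'}\N^1(Y)=M(0,a,b)/x_1M(0,a,b)$.
\end{thm}
\begin{proof}
The bimodule $T_{a,b}=D(t,a,b)/x_1D(t,a,b)=D_b'\langle\pi^a\partial_1\rangle$ does not depend on $t$. By flatness, the two-term complex given by $x_1$ on $M(t,a,b)$ computes $T_{a,b}\otimes_D^{\mathbb{L}}M$ both for $t=0$ and for $t=a$. Let $N^0_{a,b}$ and $N^1_{a,b}$ be its kernel and cokernel.

By Proposition \ref{bfunction}, for fixed $b$ and large $a$ these modules have bounded length. The stable images in an inverse system of bounded length are eventually constant. So $(N^i_{a,b})_a$ is isomorphic, as a pro-object, to its limit $N^i_b$, which has finite length. The transition maps between the cokernels have dense image, so they are surjective, and $N^1_b=N^1_{a,b}$ for large $a$.

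A resolution of $M_n$ by finite free modules, for $n\geq a,b$, represents $T_{a,b}\otimes^{\mathbb{L}}_DM$ by a complex to which the Lemma applies. Base change along $D'_{b+1}\to D'_b$ turns $T_{a,b+1}$ into $T_{a,b}$. Thus $D'_b\otimes N^i_{b+1}\cong N^i_b$, and these modules define a coadmissible sheaf $\N^i$.

For $a\geq b\gg0$, the subdomain $V$ is accessible for the lattice spanned by $\pi^a\partial_1$ and $\pi^b\partial'$. The quotient by $x_1$ of the corresponding Banach algebra on $V$ is $\D'_b(V\cap Y)\ho_{D'_b}T_{a,b}$, where $\D'_b(V\cap Y)$ is the algebra of level $b$ on $V\cap Y$. By the Lemma, the kernel and cokernel of $x_1$ on the corresponding completion of $\M(V)$ are the Banach modules $\D'_b(V\cap Y)\otimes_{D'_b}N^i_{a,b}$.

Take the limit over $a$ and then over $b$. Each inverse system involved is essentially constant or consists of Fr\'echet spaces with dense transition maps, so no $\varprojlim^1$ occurs. We obtain the stated exact sequence, with continuous maps. It is strict by the open mapping theorem.
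\end{proof}

\section{Restriction to a hyperplane: Boundedness}
The constants in Proposition \ref{near} depend on $b$. To show that $\N^0$ and $\N^1$ are bounded, we use induction on the dimension.

\subsection{General members of a pencil}\label{general}
\begin{lem}
If $M$ is bounded, then $M/(x_1-c)M$ is bounded for all but finitely many $c\in k$.
\end{lem}
\begin{proof}
Consider the finitely many cycles $Z(0,a,b)$ with $b\geq B$ and $a\gg b$. They are homogeneous in $\xi_1$. By Proposition \ref{reductions}(iii), on each component either $\xi_1=0$ or $x_1$ is algebraic over $k$. Choose $c$ so that $\{x_1=c\}$ misses every component on which $x_1$ is algebraic.

Let $G$ be a pure reduction of $M(0,a,b)$. Then $x_1-c$ is injective on $G$, and $G/(x_1-c)G$ is supported on $\xi_1=0$. So this module is finite over $k[x',\xi']$, and its cycle has degree at most $\deg Z(0,a,b)$. By Theorem \ref{limit}, applied after a translation, it is a reduction of $(M/(x_1-c)M)_b$ for $a\gg b$.
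\end{proof}

\subsection{A converse}\label{Bertini}
A property holds for \emph{very general} parameters if it holds outside countably many proper closed subsets. The use of uncountable fields to pass from finiteness of restrictions to holonomicity goes back to Caro \cite{Ca}.

\begin{prop}
Suppose that $k$ is uncountable and $d\geq1$. Let $M$ be any coadmissible $D$-module. A very general affine function $h\in k[x]$ is injective on $M$ and has the following property: if $M/hM$ is coadmissible and bounded on $\{h=0\}$, then $M$ is bounded.
\end{prop}
\begin{proof}
Fix a reduction $G_s$ of $M_s$ for each rational $s>0$. Choose $h$ outside all associated primes of all the $G_s$. We also require that the hyperplane $H=\{h=0\}$ be general for the image in $\Aa^d_k$ of each component of their supports: if the closure $C$ of this image has positive dimension, then $H$ meets the image, is transversal to the smooth locus of $C$, and $\deg(C\cap H)=\deg C$. Then $h$ is injective on each $M_s$, hence on $M$. After an affine change of coordinates, $h=x_1$.

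Suppose that $N=M/hM$ is bounded, say $\deg Z_s(N)\leq e$ for large $s$. Fix such an $s$, and take general Lagrangian coordinates $y$ in $x',\xi'$. We claim that
\begin{equation}\label{rank}
\dim_{k(y)}k(y)\otimes_{k[y]}G_s/hG_s\leq e.
\end{equation}
Let $c\in k^{d-1}$ be general. By Lemma \ref{lagr} and Nakayama's lemma, $N_s/(y-c)N_s$ has dimension at most $e$. By generic freeness, $h,y-c$ is a regular sequence on $G_s$, and $G_s/(h,y-c)G_s$ has the dimension appearing in (\ref{rank}). So $M_s/(h,y-c)M_s$ is a Banach space with this reduction. The image of $N_s/(y-c)N_s$ in it is dense, since $M$ is dense in $M_s$. This proves (\ref{rank}).

A component of the support of $G_s$ of dimension greater than $d$ would meet $\{h=0\}$ in dimension at least $d$. This intersection would have image of dimension at least $d-1$ in $\Spec k[x',\xi']$. By Lemma \ref{lagr} it would dominate $\Spec k[y]$, with infinite fibres, contradicting (\ref{rank}). So $M$ is weakly holonomic.

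By Proposition \ref{vary}(i), $Z_s$ is conic for arbitrarily large $s$. Being Lagrangian, it is then a sum $\sum m_CT^*_C\Aa^d$ of conormal varieties. If $\dim C>0$, the intersection of $T_C^*\Aa^d$ with $\{h=0\}$ dominates $T^*_{C\cap H}H$, which has degree at least $\deg C$. So (\ref{rank}) and Lemma \ref{lagr} give
\[\sum_{i>0}\delta_i(Z_s)=\sum_{\dim C>0}m_C\deg C\leq e.\]
Now apply Proposition \ref{bounded}.
\end{proof}

\subsection{Proof of Theorem \ref{C}}
In view of Theorem \ref{limit}, it remains to show that the kernel $N^0$ and the cokernel $N^1$ are bounded. Completed base change to $k'((\pi))$, for an extension $k'/k$, is exact on strict complexes and extends scalars in all cycles. So we may assume that $k$ is uncountable.

We use induction on $d$, the case $d=1$ being clear. Fix a very general linear form $h_0$ in $x'$, and put $h=h_0-c$ with $c\in k$ very general. Then Proposition \ref{Bertini} applies to $h$ and both $N^i$. Also $h$ is injective on $M$, because a prime ideal contains $h_0-c$ for at most one $c$. Finally, $M/hM$ is bounded by Lemma \ref{general}.

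As $h$ is injective on $M$ and $N^1$, the modules $N^0/hN^0$ and $N^1/hN^1$ are the kernel and cokernel of $x_1$ on $M/hM$. They are bounded by induction. Hence $N^0$ and $N^1$ are bounded. \qed

\section{Localisation on a polydisc}
\subsection{Hyperplane complements}\label{hyperplane}
\begin{prop}
Let $\M$ be bounded, and let $\iota\colon Y\to\BB^d$ and $\N^0,\N^1$ be as in Theorem \ref{limit}. There is an exact sequence
\[0\to\iota_+\N^0\to\M\to\M(*x_1)\to\iota_+\N^1\to0.\]
In particular, $\M(*x_1)$ is coadmissible and bounded.
\end{prop}
\begin{proof}
Let $V$ be a rational subdomain and $Q=\M(V)$. Let $A$ be the ring of functions on the punctured unit disc, with coordinate $z$. Substituting $x_1$ for $z$ gives an exact sequence
\[0\to A\ho_KQ\xrightarrow{x_1-z}A\ho_KQ\to\M(*x_1)(V)\to0.\]
Indeed, the corresponding sequence with $K\langle z,\pi^n/z\rangle$ in place of $A$ and the Banach algebra $\D_n(V)$ in place of $Q$ resolves the flat $\D_n(V)$-module $\D_n(V(\pi^n/x_1))$. We tensor it with $\D_n(V)\otimes Q$ and pass to the limit. Likewise, $x_1-z$ is injective on $K\langle z\rangle\ho Q$, with cokernel $Q$. By the snake lemma, the kernel and cokernel of $Q\to\M(*x_1)(V)$ are those of $x_1-z$ on $(A/K\langle z\rangle)\ho Q$.

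Now $A/K\langle z\rangle=\w{K[\partial_z]}z^{-1}$, and $\partial_1$ is bounded for each of the defining seminorms of $Q$. So
\[\w{K[\partial]}\ho Q\to(A/K\langle z\rangle)\ho Q,\qquad\partial^n\otimes q\mapsto(\partial_z+\partial_1)^n(z^{-1}\otimes q)\]
is an isomorphism: it is translation by $\partial_1$ on entire functions with values in $Q$. Since $x_1-z$ commutes with $\partial_z+\partial_1$, this isomorphism identifies it with $1\otimes x_1$. The functor $\w{K[\partial]}\ho-$ is exact on strict sequences of Fr\'echet spaces, so Theorem \ref{limit} yields the required sequence on $V$.

Its maps are continuous and commute with all $x_j$ and $\partial_j$, so they are $\w{\D}(V)$-linear by density. Extensions of coadmissible modules are coadmissible, and the last assertion follows from Theorem \ref{C} and Lemma \ref{bounded}.
\end{proof}

\subsection{Hypersurface complements}\label{localisable}
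\begin{thm}
Let $\M$ be a coadmissible module on $\BB^d$.
\begin{enumerate}[(i)]
\item If $\M$ is bounded, then $\M(*g)$ is coadmissible and bounded for all $g\in\O(\BB^d)$.
\item If $k$ is uncountable and $\M(*g)$ is coadmissible for all $g$, then $\M$ is bounded.
\end{enumerate}
\end{thm}
\begin{proof}
(i) Scale $g$ into $R\langle x\rangle$ and let $\gamma$ be its graph. Apply Proposition \ref{hyperplane} to $\gamma_+\M$ and the new coordinate, and use Lemma \ref{recall} and Lemma \ref{bounded}(iii).

(ii) We use induction on $d$, the case $d=0$ being trivial. Choose $h$ as in Proposition \ref{Bertini}, and let $\iota$ be the inclusion of $\{h=0\}$. The kernel of $\M\to\M(*h)$ is coadmissible, is supported on this hyperplane, and has no global sections killed by $h$. So it is zero, and we have an exact sequence
\[0\to\M\to\M(*h)\to\iota_+\N\to0\]
with $\N$ coadmissible. The snake lemma for $h$ identifies the global sections of $\N$ with $M/hM$, where $M=\M(\BB^d)$. By exactness, $(\iota_+\N)(*g)=\M(*hg)/\M(*g)$ is coadmissible for every $g$. Hence so is $\N(*g)$, by Lemma \ref{recall}. By induction $\N$ is bounded, and therefore so is $\M$.
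\end{proof}

\section{Modules of finite multiplicity}
\subsection{Definition and local cohomology}\label{loccoh}
\begin{defn}
A coadmissible $\w{\D}_X$-module $\M$ has \emph{finite multiplicity} if there are an admissible affinoid covering $(X_\alpha)$ of $X$ and closed embeddings $\iota_\alpha\colon X_\alpha\to\BB^{d_\alpha}$ such that each $\iota_{\alpha+}(\M|_{X_\alpha})$ is bounded.
\end{defn}
Such a module is weakly holonomic, by \ref{recall}(c). The functor $\iota_+$ commutes with completion of coherent $\D$-modules and with exterior products. So by Lemma \ref{bounded}, completions of holonomic $\D_X$-modules have finite multiplicity, and exterior products preserve finite multiplicity. So does $\iota^\natural$ on modules supported on a smooth closed subspace, since we can compose embeddings.

\begin{prop}
Let $\M$ have finite multiplicity, and let $Z\subset X$ be closed analytic with complement $j\colon U\to X$. Then $\mathrm{R}^ij_*(\M|_U)$ and $\underline{H}^i_Z(\M)$ are coadmissible of finite multiplicity.
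\end{prop}
\begin{proof}
We may assume that $X=X_\alpha$ and $Z=\{g_1=\dots=g_r=0\}$. By \ref{recall}(d), the sheaves in question are the cohomology sheaves of the \v{C}ech complex with terms $\M(*g_{i_1}\cdots g_{i_q})$ and of its augmentation by $\M$. By Theorem \ref{localisable}(i) and Lemma \ref{recall}, these terms are coadmissible and become bounded under $\iota_{\alpha+}$. Now use Lemma \ref{bounded}(i).
\end{proof}

\subsection{Inverse images and tensor products}\label{pullback}
For a closed embedding $\iota\colon Y\to X$, put $\mathrm{L}_i\iota^*\M=\mathcal{T}or_i^{\O_X}(\O_Y,\M)$. A general morphism $f\colon Y\to X$ locally has a closed graph $\gamma\colon Y\to Y\times X$, and we put $\mathrm{L}_if^*\M=\mathrm{L}_i\gamma^*(\O_Y\boxtimes\M)$. The derived completed tensor products of $\M$ and $\M'$ are the sheaves $\mathrm{L}_i\Delta^*(\M\boxtimes\M')$, where $\Delta$ is the diagonal.

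\begin{prop}
If $\M$ and $\M'$ have finite multiplicity, all these sheaves are coadmissible of finite multiplicity. Moreover, $\mathrm{L}_0f^*\M$ is the completed inverse image $f^*\M$. In particular, finite multiplicity is preserved by restriction to admissible open subspaces.
\end{prop}
\begin{proof}
It suffices to treat a closed embedding $\iota$ of codimension $c$, with complement $j$. Locally $Y$ is cut out by a regular sequence $g_1,\dots,g_c$. Its Koszul complex is exact on each term of the \v{C}ech complex for $\mathrm{R}j_*j^*\M$. Hence
\[\O_Y\otimes^{\mathbb{L}}\M\cong\O_Y\otimes^{\mathbb{L}}\mathrm{R}\underline{\Gamma}_Y(\M).\]
By Proposition \ref{loccoh} and \ref{recall}(c), it follows that $\mathrm{L}_i\iota^*\M\cong\iota^\natural\underline{H}_Y^{c-i}(\M)$, which has finite multiplicity.

The same computation applies to sections over an affinoid $V$. For $i=0$, the isomorphism is induced by the continuous map $m\mapsto[m/g_1\cdots g_c]$, so $\sum g_l\M(V)$ is closed. When $\iota$ is the graph of a morphism of affinoids $V\to V'$, the quotient is therefore $\O(V)\ho_{\O(V')}\M(V')$.
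\end{proof}

\subsection{Proof of Theorem \ref{B}}\label{independent}
Propositions \ref{loccoh} and \ref{pullback} show that finite multiplicity implies $(**')$. Conversely, let $k$ be uncountable and let $\M$ satisfy $(**')$. Let $V\subset X$ be a connected affinoid open and $\iota\colon V\to\BB^d$ a closed embedding. For $0\neq g\in\O(V)$, the kernel and cokernel of $\M|_V\to\M|_V(*g)$ are coadmissible, and hence so is $\M|_V(*g)$. By Lemma \ref{recall} and Theorem \ref{localisable}(ii), $\iota_+(\M|_V)$ is bounded. \qed

\begin{cor}
For any $k$, if $\M$ has finite multiplicity, then $\iota_+(\M|_V)$ is bounded for every affinoid open $V\subset X$ and every closed embedding $\iota\colon V\to\BB^d$.
\end{cor}
\begin{proof}
Boundedness is unaffected by extending $k$, so we may assume that $k$ is uncountable. Then apply the argument above.
\end{proof}

\subsection{Projective direct images}\label{projective}
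Up to a shift, the direct images of $\M$ under $p\colon\PP^r\times X\to X$ are the sheaves
\[\mathcal{H}^i(\M)=\mathrm{R}^ip_*(\Omega^\bullet_{\PP^r\times X/X}\otimes\M).\]
Their coadmissibility follows from the classical argument with induced modules; compare \cite{Bo1} in mixed characteristic.

\begin{prop}
If $\M$ has finite multiplicity, then each $\mathcal{H}^i(\M)$ is coadmissible of finite multiplicity.
\end{prop}
\begin{proof}
First let $X=\BB^d$. For an affinoid subdomain $V\subset X$, let $C(V)$ be the relative \v{C}ech--de Rham complex of $\M$ for the standard affinoid covering of $\PP^r\times V$. Let $\D_n$ be the sheaf of Banach algebras defined by $\pi^n$ times the tangent sheaf of the standard formal model. Let $C_n(V)$ be the analogous complex for $\M_n=\D_n\otimes\M$.

A coherent $\D_n$-module has a coherent lattice: choose lattices on the standard charts and take the sections lying in all of them. The reduction of this lattice is a coherent sheaf on $T^*\PP^r_k\times\Aa_k^{2d}$, which is projective over an affine scheme. A high twist of it is globally generated and has no $\mathrm{H}^1$, so its generators lift. Thus $\M_n$ has a left resolution by finite sums of modules $\D_n\otimes\O(-m)$.

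For such a module, the cohomology of the complex over $V$ is $\mathrm{H}^{i-r}(\PP^r,\Omega^r(-m))\otimes_K\D_n(V)$. By descending induction on $i$ and \ref{recall}(a), $\mathrm{H}^i(C_n(X))$ is finitely generated over $D_n$, and
\[\D_n(V)\otimes_{D_{n+1}}\mathrm{H}^i(C_{n+1}(X))\cong\mathrm{H}^i(C_n(V))\]
for large $n$. Passing to the limit shows that $\mathcal{H}^i(\M)$ is coadmissible, with global sections $N^i=\mathrm{H}^i(C(X))$.

To prove boundedness, we may assume that $k$ is uncountable and use induction on $d$. Let $h\in k[x]$ be a very general affine function. It is injective on each $N^i$, and on the sections of $\M$ over each chart $\BB^r\times\BB^d$. By Corollary \ref{independent} and Theorem \ref{limit}, it is injective on $C(X)$, and $C(X)/hC(X)$ is the complex attached to the restriction of $\M$ to $\PP^r\times\{h=0\}$. This restriction has finite multiplicity, so $N^i/hN^i$ is bounded by induction. Hence $N^i$ is bounded, by Proposition \ref{Bertini}.

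In general, we may assume that there is a closed embedding $\iota\colon X\to\BB^d$. The bounded modules $\mathcal{H}^i((1\times\iota)_+\M)$ are supported on $X$. Applying $\O_X\otimes^{\mathbb{L}}-$ and \ref{recall}(c) identifies their images under $\iota^\natural$ with the $\mathcal{H}^i(\M)$.
\end{proof}

\subsection{Proof of Theorem \ref{A}}
By Corollary \ref{independent}, finite multiplicity can be tested on any affinoid covering, with any embeddings. So Lemma \ref{bounded}(i) gives the Serre property and finite length, and direct images under closed embeddings preserve finite multiplicity. Completions of holonomic modules, parts (i)--(iii) and the rest of (v) were treated in \ref{loccoh}, \ref{pullback} and \ref{projective}.

For (iv), we may assume that there is a closed embedding $\iota\colon X\to\BB^d$. By Lemma \ref{bounded}(ii), $\mathbb{D}\iota_+\M$ is bounded. In local coordinates, flat base change and Rees' lemma identify the $\Ext$ groups of $\iota_+\M$ with the direct images of those of $\M$, shifted by the codimension, as in the proof of \cite[Proposition 6.1]{ABW}. So $\mathbb{D}\M$ is locally isomorphic to $\iota^\natural\mathbb{D}\iota_+\M$, and has finite multiplicity. \qed

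\section{Examples}\label{examples}
\subsection{Unbounded multiplicity}
The weakly holonomic module of infinite length in \cite[\S8.1]{ABW} is $D/DP$, where $d=1$ and $P=\prod_{m\geq0}(1-\pi^m\partial)$. Its cycle $Z_n$ is the divisor of $\xi^n(1-\xi)$, which has degree $n+1$. So it is not bounded.

\subsection{Unequal levels}
Let $f\in k[x_2]$ be non-constant, and let $M$ be the direct image of the structure sheaf of the curve $x_1=\pi f(x_2)$ in $\BB^2$. Every $Z_n$ is the plane $x_1=\xi_2=0$. However, $Z(0,b+1,b)$ is given by $x_1=\xi_2+f'\xi_1=0$, and has degree $\deg f$. So the cycles in Theorem \ref{unequal} cannot be bounded in terms of the $Z_n$ alone.

\subsection{Mixed characteristic}
The definition of boundedness makes sense over a $p$-adic field, and $D/D(x\partial-\lambda)$ is bounded for every $\lambda\in\ZZ_p$. If $\lambda$ has type zero, the direct image of its restriction to the punctured disc is not coadmissible, by Bitoun and Bode \cite[Theorem 5.2]{BB}. So the hypothesis on $k$ cannot be removed from Theorems \ref{A} and \ref{B}.

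\end{document}
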